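\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\flux}{flux}

\title{Knotted branch sets of $\Z/2$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every link in Euclidean three-space is, up to a small isotopy, the branch set of a nondegenerate $\Z/2$-harmonic function of polynomial growth, and we determine which compact submanifolds occur in higher dimensions. We also realize these submanifolds as branch sets of stable minimal hypersurfaces, and of $\Z/2$-harmonic one-forms on closed manifolds with generic or hyperbolic metrics.
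\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a Riemannian manifold of dimension $n\ge3$, and let $Z\subset M$ be a nonempty compact submanifold of codimension two, without boundary. Let $\cI$ be a flat Euclidean line bundle over $M\setminus Z$ with holonomy $-1$ around every meridian. These data determine a double branched cover of $M$, with deck involution $\tau$. Sections of $\cI$ correspond to functions on the cover with $f\circ\tau=-f$, which Guth and Manolescu call \emph{real functions} \cite{GM}. In terms of a complex coordinate $z$ normal to $Z$ and coordinates $t$ along $Z$, a harmonic section of finite energy has leading term $\Re(A(t)z^{1/2})$. It is a \emph{$\Z/2$-harmonic function} with \emph{branch set} $Z$ if $A\equiv0$. It is \emph{nondegenerate} if
\begin{equation}\label{eq:nondeg}
u=\Re\big(B(t)z^{3/2}\big)+o(|z|^{3/2}),\qquad B\text{ nowhere zero}.
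\end{equation}
A \emph{nondegenerate $\Z/2$-harmonic one-form} is a closed and coclosed $\cI$-valued one-form that is, near $Z$, the differential of such a function.

These objects arise in Taubes's compactness theorem for $\mathrm{PSL}_2(\mathbb C)$ connections \cite{Taubes}, and as linear models for branched minimal and calibrated submanifolds. The equation $A\equiv0$ is a free boundary condition on $Z$, whose deformation theory is due to Donaldson \cite{D1}. A basic problem is to find which submanifolds can satisfy it.

Much is known if one is free to design the metric; see \cite{Salm,CHY,CH}. In particular, Chen, He and Salm \cite{CHS} realized every $Z\subset\R^n$ with trivial normal bundle, using a metric that is Euclidean outside a compact set. For the Euclidean metric itself, the only entire nondegenerate examples with compact branch set that we know of are branched along ellipsoids. They were found by Donaldson \cite{D2} and Yan \cite{Y1}; see also Zhou \cite{Zhou}. Moreover, Li, Mashayekhi and Zhang showed that there are no others with nondegenerate quadratic asymptotics (see the account in \cite{CHS}).

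In this paper we solve the Euclidean problem. Note that for $Z\subset\R^n$ the bundle $\cI$ exists, is unique, and is trivial near infinity.

\begin{definition}\label{def:admissible}
For $k$ odd, let $\cB_k\to Z$ be the rank two bundle whose fiber consists of the sections $\Re(cz^{k/2})$, $c\in\mathbb C$, of $\cI$ over the punctured normal plane. We call $Z\subset\R^n$ \emph{admissible} if $\cB_3$ has a nowhere zero section.
\end{definition}

\begin{thm}\label{thm:euclid}
A compact submanifold $Z\subset\R^n$ of codimension two is isotopic to the branch set of a nondegenerate $\Z/2$-harmonic function $u$ on Euclidean $\R^n$ if and only if it is admissible. In that case the isotopy can be taken $C^\infty$-small, and $u$ can be chosen so that $u=p+O(|x|^{2-n})$ at infinity, for a harmonic polynomial $p$.
\end{thm}

Admissibility is easy to check in the main cases.

\begin{cor}\label{cor:links}
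Up to isotopy, every link in $\R^3$ and every orientable $Z\subset\R^n$ is such a branch set. A closed surface in $\R^4$ is one if and only if each of its components has normal Euler number zero.
\end{cor}

We can also prescribe part of the zero set. By a \emph{spanning hypersurface} for $Z$ we mean a compact hypersurface with boundary $Z$ and no closed components. It need not be orientable.

\begin{thm}\label{thm:nodal}
Let $F\subset\R^n$ be a spanning hypersurface for $Z$. Then there is a nondegenerate $\Z/2$-harmonic function $u$ of polynomial growth, with branch set $Z'$, and a $C^1$ spanning hypersurface $F'$ for $Z'$, such that $(F',Z')$ is isotopic to $(F,Z)$ and $u$ vanishes transversely along $F'\setminus Z'$.
\end{thm}

For $n=3$, the real Heegaard surfaces of \cite{GM} are lifts of spanning surfaces. Thus every real Heegaard surface in a double branched cover of $S^3$ lies, up to isotopy, in the zero set of a real function that is harmonic for the Euclidean metric.

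There are versions of Theorem~\ref{thm:euclid} in two other settings. The first is nonlinear. Branched stable minimal hypersurfaces were constructed as two-valued graphs by Simon and Wickramasekera \cite{SW}, Krummel \cite{Krummel}, and Franceschini, Mazzeo and Minter \cite{FMM}. In those works the branch set is held in place by a symmetry. We need none.

\begin{thm}\label{thm:minimal}
Let $Z$ be an admissible submanifold of an open ball $\Omega\subset\R^n$. There is a $C^{1,1/2}$ two-valued function on $\Omega$ whose graph is a stable branched minimal hypersurface in $\Omega\times\R\subset\R^{n+1}$, with branch set exactly $Z'\times\{0\}$, where $Z'$ is $C^\infty$-close to $Z$.
\end{thm}

The second setting is that of closed manifolds. He, Wentworth and Zhang \cite{HWZ} found $\Z/2$-harmonic one-forms for every metric on a Haken or reducible three-manifold, without control of the branch set. The nondegenerate examples in \cite{He,Salm,Y2,CH,CHS} use metrics that are symmetric or are built for the purpose. Let us say that a closed Riemannian manifold $M$ \emph{carries} $Z\subset\R^n$ if it has a nondegenerate $\Z/2$-harmonic one-form whose branch set is the image of $Z$ under an embedding $\R^n\to M$.

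\begin{thm}\label{thm:closed}
Let $Z\subset\R^n$ be admissible.
\begin{enumerate}
\item There is an integer $b$ such that, on every closed connected $n$-manifold $M$ with $b_1(M)\ge b$, all metrics in an open dense set carry $Z$.
\item Every closed arithmetic hyperbolic $n$-manifold with $b_1>0$ has a finite cover that carries $Z$ with its hyperbolic metric.
\end{enumerate}
\end{thm}

By Agol's theorem \cite{Agol}, part (2) applies to all closed arithmetic hyperbolic three-manifolds, after passing to a cover. Our proofs give no effective bound on $b$ or on the degree of $p$.

Our setting resembles that of Guth and Manolescu's analysis of families of real functions \cite[Section 3]{GM}. There, everything away from the fixed set reduces to the non-equivariant theory. On the fixed set, oddness leaves few singularities, with few unfolding parameters. Here the singularity is \eqref{eq:nondeg}, whose real unfolding has exactly as many parameters as there are directions in which to move $Z$. (No Floer theory is needed.) Our analysis builds on two sources: Donaldson's deformation argument \cite{D1}, and the method of Enciso and Peralta-Salas \cite{EP}, in which a stable local solution is made global by Runge approximation. The difficulty in combining them is that moving $Z$ changes the solution everywhere, while the Runge approximants are uncontrolled away from $Z$. We therefore need a stability theorem whose constants see only a neighborhood of $Z$.

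In Section~\ref{sec:singularities} we describe the unfolding, construct local solutions, and deduce Corollary~\ref{cor:links} from Theorem~\ref{thm:euclid}.

In Section~\ref{sec:families} we extend Donaldson's deformation theorem to equations with a source term and a minimal surface nonlinearity.

In Section~\ref{sec:constructing} we prove the uniform stability theorem and the approximation lemma.

In Section~\ref{sec:euclid} we prove Theorems~\ref{thm:euclid}, \ref{thm:nodal} and \ref{thm:minimal}.

Finally, in Section~\ref{sec:closed} we prove Theorem~\ref{thm:closed}, by showing that it suffices for the ordinary harmonic one-forms to realize enough jets at one point.

\section{Singularities of real harmonic functions}\label{sec:singularities}

We identify a neighborhood of $Z$ with a disk bundle in its normal bundle $N$. A local orthonormal frame of $N$ gives coordinates $(z,t)$, and we write $z=re^{i\theta}$. The fiberwise Laplacian $\Delta_z$ does not depend on the frame. We regard sections of $\cB_k$ as sections of $\cI$ near $Z$; they are annihilated by $\Delta_z$.

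\subsection{The cubic singularity}
For a section $\beta=\Re(Bz^{3/2})$ of $\cB_3$, differentiation in a normal direction gives a bundle map
\begin{equation}\label{eq:J}
J_\beta\colon N\to\cB_1,\qquad J_\beta(v)=\tfrac32\Re\big(Bv\,z^{1/2}\big).
\end{equation}
It is an isomorphism precisely when $\beta$ is nowhere zero.

\begin{rem}
On the cover, put $z=w^2$. The tangent space to the orbit of the germ $\Re(w^3)$ under equivariant coordinate changes consists of the odd germs vanishing to third order. Hence $\Re(w^3+Aw)$ is a miniversal real deformation, in the terminology of \cite{GM}, and \eqref{eq:J} says that translations of the branch point supply both of its parameters. This fails for the next model $w^5+Bw^3+Aw$, the complex counterpart of the $A_4$ singularity in \cite{GM}.
\end{rem}

\begin{lemma}\label{lem:spanning}
Let $F$ be a spanning hypersurface for $Z\subset\R^n$ that is a union of normal rays near $Z$. There is a section $f$ of $\cI$ vanishing transversely and exactly on $F\setminus Z$. There is also a nowhere zero section $\beta$ of $\cB_3$ that vanishes on these rays, with $d\beta$ a positive multiple of $df$ there.
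\end{lemma}

\begin{proof}
The holonomy of $\cI$ along a loop is given by its mod $2$ intersection number with $F$, so $f$ exists. On each small normal circle $f$ has one zero. There is a unique $\Re(Az^{1/2})\in\cB_1$ with $|A|=1$ that has the same zero and the same sign as $f$. Put $\beta=-\Re(A^3z^{3/2})$. If $Az^{1/2}=x+iy$, then $\beta=x(3y^2-x^2)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
An orientable $Z$ has a Seifert hypersurface, so it is admissible by Lemma~\ref{lem:spanning}. For a surface in $\R^4$, the bundles $\cB_3$, $N$ and $TZ$ have the same orientation character. The twisted Euler numbers on each component satisfy $2e(\cB_3)=\pm3e(N)$, and $e(\cB_3)$ is the only obstruction to a nowhere zero section. Now apply Theorem~\ref{thm:euclid}.
\end{proof}

\subsection{Local solutions}
By Whitney approximation, a $C^\infty$-small isotopy makes $Z\subset\R^n$ real analytic. Then $\cB_3$ is an analytic bundle, and its analytic sections are dense among its smooth ones.

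\begin{lemma}\label{lem:local}
Let $Z\subset\R^n$ and $\beta=\Re(Bz^{3/2})$ be real analytic. Near $Z$ there is a harmonic section of $\cI$ of the form $u_0=\Re(z^{3/2}\varphi)$, where $\varphi(z,\bar z,t)$ is analytic and equals $B$ along $Z$.
\end{lemma}

\begin{proof}
In an analytic frame of $N$, the Euclidean Laplacian is
\[
\Delta=4\partial_z\partial_{\bar z}+m\,\partial_z+\bar m\,\partial_{\bar z}+\Lambda .
\]
Here $m$ is analytic, and $\Lambda$ is a second order operator in $\partial_t$ and $\partial_\theta$ with analytic coefficients. Complexify, and take $w=z^{1/2}$ and $\zeta=\bar z$ as independent variables. Then $\partial_\theta=i(\frac12w\partial_w-\zeta\partial_\zeta)$, and $\Delta U=0$ becomes
\begin{equation}\label{eq:goursat}
\partial_w\partial_\zeta U+\tfrac14m\,\partial_wU+\tfrac12w(\bar m\,\partial_\zeta+\Lambda)U=0 .
\end{equation}
We impose $U=B(t)w^3$ on $\{w=0\}\cup\{\zeta=0\}$. The Goursat theorem \cite[Theorem 5.1.1]{Hormander} says that an analytic linear equation $\partial_w\partial_\zeta U=\sum_{|\gamma|\le2}a_\gamma\partial^\gamma U$ with such data has a unique analytic solution near any point of $\{w=\zeta=0\}$ at which the second order coefficients $a_\gamma$ vanish. This applies to \eqref{eq:goursat}.

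By uniqueness, $U$ is odd in $w$. The function $U_1=\partial_wU|_{w=0}$ satisfies $\partial_\zeta U_1+\frac14mU_1=0$ and vanishes at $\zeta=0$, so it is zero. Thus $U=z^{3/2}\varphi$ with $\varphi(z,0,t)=B(t)$. Uniqueness also shows that rotating the frame does not change $U$, and that reflecting it replaces $U$ by $\bar U$. Hence the sections $\Re U$ fit together.
\end{proof}

\subsection{Sections of finite energy}
On a normal circle, the Fourier modes of a section of $\cI$ lie in $\Z+\frac12$. On a tubular neighborhood $T$ of $Z$ we therefore have
\begin{equation}\label{eq:hardy}
\|u/r\|_{L^2(T)}\le C\|\nabla u\|_{L^2(T)} .
\end{equation}
Let $M$ be $\R^n$ or a closed connected manifold. Let $\cW$ be the completion, in the norm $\|\nabla u\|_{L^2}$, of the smooth sections of $\cI$ with compact support in $M\setminus Z$. By \eqref{eq:hardy}, this norm controls the $L^2$ norm on compact subsets of $M$. Also by \eqref{eq:hardy}, cutting off near $Z$ shows that every section of finite energy with compact support in $M$ lies in $\cW$. In particular, $Z$ contributes no boundary term to Green's formula for such sections.

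For compactly supported $\nu\in L^2$, let $G_M\nu\in\cW$ be the unique solution of $-\Delta G_M\nu=\nu$. If $\nu$ is supported in $T$, then \eqref{eq:hardy} gives
\begin{equation}\label{eq:green}
\|G_M\nu\|_{L^2(T)}+\|\nabla G_M\nu\|_{L^2(M)}\le C\|\nu\|_{L^2},
\end{equation}
where \emph{$C$ depends only on the metric on $T$}. On $\R^n$ we have $G_{\R^n}\nu=O(|x|^{2-n})$ at infinity.

\section{Families of branch sets}\label{sec:families}

In this section $M$ is closed and connected. We fix $Z$, $\cI$, a Euclidean structure on $N$, and a tubular neighborhood $T$. A metric on $M$ is \emph{adapted} if it induces the given Euclidean structure on the conormal bundle $N^*$. We use the language of tame spaces and smooth tame maps from \cite{Hamilton}.

\subsection{Function spaces}
Extend $r$ to a positive smooth function on $M\setminus Z$, and fix a cutoff $\chi(r)$ that is $1$ near $Z$ and is supported in the interior of $T$. Give $M\setminus Z$ a metric with a cylindrical end, whose cross section is the unit circle bundle $SN$ and whose axial coordinate is $s=\log r$. Let $H=\bigcap_kH^k$ be the intersection of the $L^2$ Sobolev spaces of this metric. Near $Z$, the derivatives involved are $r\partial_r$, $\partial_\theta$ and $\partial_t$; we call these \emph{tangential}. The dyadic spectral projections of the cylindrical Laplacian show that $H$ is a tame space. Note that $L^2(M)=r^{-1}H^0$. Define the tame spaces
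\[
\cS=\chi C^\infty(SN)\oplus r^{1/2}H,\qquad
D=\chi\Gamma(\cB_1)\oplus rH,\qquad
E=\chi\Gamma(\cB_3)\oplus r^2H .
\]
We use $H$ and $\cS$ for functions and tensors on $M$, twisted by $\cI$ or not, whereas $D$ and $E$ consist of sections of $\cI$. The first component of an element of $D$ or $E$ is its \emph{leading term}.

We have $C^\infty(M)\subset\cS$, $r^{1/2}\cS\subset H$ and $E\subset r^{3/2}\cS$. By the Sobolev and interpolation inequalities, tangential derivatives, products and composition with smooth functions are smooth tame operations on $\cS$. So is multiplication $\cS\times H\to H$.

\begin{lemma}\label{lem:model}
Let $j\in\{0,1\}$. Suppose $u\in r^jH$ is a section of $\cI$ supported in $T$, and $\Delta_zu\in r^{j-1}H$. Then $u\in\chi\Gamma(\cB_{2j+1})\oplus r^{j+1}H$. Its two components are obtained from $\Delta_zu$ by fixed tame linear operators.
\end{lemma}

\begin{proof}
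On $\R\times SN$ we have $r^2\Delta_z=\partial_s^2+\partial_\theta^2$. Conjugate by $e^{\gamma s}$ and take Fourier transforms in $s$ and $\theta$, with $t$ as a parameter. The operator becomes multiplication by $(i\xi+\gamma)^2-\ell^2$, where $\ell\in\Z+\frac12$. For $\gamma\in\Z$ this is bounded away from zero, so there is a tame inverse $K_\gamma$ on the Sobolev spaces with weight $e^{\gamma s}$.

The section $h=r^2\Delta_zu$ lies in these spaces for both $\gamma=j$ and $\gamma=j+1$, and $u=K_jh$. Moving the contour from one weight to the other crosses only the poles with $|\ell|=j+\frac12$. Hence $K_jh-K_{j+1}h$ is a section of $\cB_{2j+1}$. Its coefficient is a constant multiple of $\int e^{-(j+1/2)s}h_\ell\,ds$, where $h_\ell$ is the corresponding Fourier coefficient. This integral and its $t$-derivatives are bounded by Cauchy--Schwarz.
\end{proof}

\subsection{The linear theory}
Consider a smooth tame family of operators
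\[
L=-\dv_g(a\nabla\,\cdot\,),
\]
where $g$ is adapted and $a\in\id+r\cS$ is symmetric and uniformly positive. A derivative in $z$ is $r^{-1}$ times a tangential derivative, and the coefficients of the second derivatives in $z$ agree with those of $-\Delta_z$ modulo $r\cS$. So, near $Z$,
\begin{equation}\label{eq:L}
L=-\Delta_z+r^{-1}R,
\end{equation}
where $R$ is a second order tangential operator with coefficients in $\cS$. In particular $L$ maps $D$ to $r^{-1}H$, and $E$ to $H$.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item The operators $L\colon D\to r^{-1}H$ have a smooth tame family of inverses. We write $A(f)\in\Gamma(\cB_1)$ for the leading term of $L^{-1}f$.
\item There are smooth tame families of linear maps $\Theta\colon\Gamma(\cB_1)\to H$ and $\Pi\colon H\to E$ such that $L\Pi f=f-\Theta A(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Elements of $D$ have finite energy, so $L$ is injective on $D$. Given $f\in r^{-1}H$, let $u\in\cW$ be the weak solution of $Lu=f$.

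Choose finitely many smooth vector fields on $M$ that are tangent to $Z$ and span the tangential derivatives. Their flows preserve $Z$, so we may take difference quotients of the weak equation along them. The Lie derivatives of order at most $j$ of its coefficients are bounded by a tame seminorm $\|L\|_j$. Let $\|u\|_k$ be the sum of the $\cW$-norms of all derivatives of $u$ of order at most $k$ along these fields. We obtain
\[
\|u\|_k\le C_k\Big(\|rf\,d\mathrm{vol}_g\|_{H^k}+\sum_{j=1}^k\|L\|_j\|u\|_{k-j}\Big).
\]
Induction and interpolation turn this into a tame estimate. By \eqref{eq:hardy}, $u$ lies in $H$ with tame bounds.

Now \eqref{eq:L} gives $\Delta_z(\chi u)\in r^{-1}H$, so $u\in D$ with tame bounds by Lemma~\ref{lem:model}. The identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$ gives continuity in the parameters. Finally, a tame family of inverses to a smooth tame family is smooth tame \cite[II.3.1.1]{Hamilton}.

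(2) Let $\alpha\in\Gamma(\cB_1)$. By \eqref{eq:L}, we have $L(\chi\alpha)\in\chi r^{-1/2}c+H$ for a unique smooth section $c$ over $SN$. We solve
\[
\Delta_z\big(r^{3/2}(b+b'\log r)\big)=r^{-1/2}c
\]
mode by mode, taking $b_\ell=c_\ell/(\frac94-\ell^2)$ for $|\ell|\ne\frac32$, and $b'_\ell=c_\ell/3$ for $|\ell|=\frac32$. The other coefficients are zero. Put
\[
\Theta\alpha=L\big(\chi\alpha+\chi r^{3/2}(b+b'\log r)\big).
\]
The added term lies in $rH$, so $A(\Theta\alpha)=\alpha$, and \eqref{eq:L} shows that $\Theta\alpha\in H$.

For $f\in H$, put $\Pi f=L^{-1}(f-\Theta A(f))$. Its leading term in $D$ is zero, so $\Pi$ is a smooth tame family of maps to $rH$. By \eqref{eq:L}, $f\mapsto\Delta_z(\chi\Pi f)$ is a smooth tame family of maps to $H$. Lemma~\ref{lem:model} with $j=1$ completes the proof.
\end{proof}

\subsection{The deformation theorem}
We use the following form of the Nash--Moser theorem.

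\begin{thm}[{\cite[III.3.3.1]{Hamilton}}]\label{thm:NM}
Let $\cF(x,y)$ be a smooth tame map between tame spaces, defined near a point $(x_0,y_0)$ at which it vanishes. Suppose there are smooth tame maps $P(x,y)f$ and $Q(x,y)(e,f)$, linear in $f$ and bilinear in $(e,f)$ respectively, with
\[
D_x\cF(x,y)\,P(x,y)f=f+Q(x,y)\big(\cF(x,y),f\big).
\]
Then there is a smooth tame map $x(y)$, defined near $y_0$, with $x(y_0)=x_0$ and $\cF(x(y),y)=0$.
\end{thm}

For a metric $g$ and a small real number $\eta$, put
\[
\cN(g,\eta;u)=-\dv_g\Big(\frac{\nabla u}{\sqrt{1+\eta|\nabla u|^2}}\Big).
\]
Fix a smooth function $\kappa$ on $M$ that vanishes on $T$. The next result extends \cite[Theorem 1]{D1}, and the use of Theorem~\ref{thm:NM} in its proof follows Donaldson.

\begin{thm}\label{thm:deform}
Let $g_0$ be adapted. Suppose $u_0\in E$ has nowhere zero leading term and satisfies $-\Delta_{g_0}u_0=\kappa\rho_0$, with $\rho_0\in H$. Then for all $(g,\eta,\rho)$ near $(g_0,0,\rho_0)$ there are a diffeomorphism $\Phi$ supported in $T$ and a section $u\in E$ with
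\[
\cN(\Phi^*g,\eta;u)=\kappa\rho .
\]
The metric $\Phi^*g$ is adapted. The pair $(\Phi,u)$ depends smoothly on $(g,\eta,\rho)$, and equals $(\id,u_0)$ at $(g_0,0,\rho_0)$.
\end{thm}

\begin{proof}
Let $V$ be a small section of $N$. Restriction to the fibers identifies the conormal bundle of the graph of $V$ with $N^*$. The metric $g$ induces a quadratic form on it, which we regard as a positive symmetric endomorphism $q$ of $N$. Define
\[
\Phi_{V,g}(z,t)=\big(z+\chi(r)(V(t)+(q^{1/2}-\id)z),\ t\big).
\]
For $(V,g)$ near $(0,g_0)$ this is a diffeomorphism, and $\Phi_{V,g}^*g$ is adapted. Put
\[
\cF(V,u;g,\eta,\rho)=\cN(\Phi_{V,g}^*g,\eta;u)-\kappa\rho .
\]
For $u\in E$ we have $\nabla u\in r^{1/2}\cS$. The nonlinear part of $\cN$ is thus the divergence of an element of $r^{3/2}\cS$, and lies in $r^{1/2}\cS\subset H$. Together with \eqref{eq:L}, this shows that $\cF$ is a smooth tame map to $H$. Its derivative $L=D_u\cF$ has
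\[
a=(1+\eta|\nabla u|^2)^{-1/2}\,\id-\eta(1+\eta|\nabla u|^2)^{-3/2}\,\nabla u\otimes\nabla u\ \in\ \id+r\cS ,
\]
so Lemma~\ref{lem:linear} applies to it.

Given $v\in\Gamma(N)$, let $X_v$ be the derivative of $\Phi_{V,g}^{-1}\circ\Phi_{V+\lambda v,g}$ at $\lambda=0$. This vector field is supported in $T$, and equals $q^{-1/2}v$ along $Z$. It maps $H$ to $r^{-1}H$ and $E$ to $D$. If $\beta$ is the leading term of $u$, then the leading term of $X_vu$ is
\[
Jv:=J_\beta(q^{-1/2}v).
\]
By \eqref{eq:J}, the bundle map $J$ is invertible near the base point.

The operator $\cN$ commutes with local diffeomorphisms of $M\setminus Z$, and $X_v(\kappa\rho)=0$. Differentiating along the flow of $X_v$, we get
\begin{equation}\label{eq:natural}
D_V\cF\,v=X_v\cF-L(X_vu).
\end{equation}
Therefore $A(D_V\cF\,v)=A(X_v\cF)-Jv$. Given $f\in H$, define
\[
v=-J^{-1}A(f),\qquad \dot u=\Pi(f-D_V\cF\,v)\in E .
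\]
Then $A(f-D_V\cF\,v)=-A(X_v\cF)$, and Lemma~\ref{lem:linear} gives
\[
D_V\cF\,v+L\dot u=f+\Theta A(X_v\cF).
\]
Theorem~\ref{thm:NM} now applies, with $Pf=(v,\dot u)$ and $Q(e,f)=\Theta A(X_ve)$.
\end{proof}

We write $\hat u=u\circ\Phi^{-1}$. It solves $\cN(g,\eta;\hat u)=\kappa\rho$ away from $\Phi(Z)$, and equals $u$ outside $T$. Since $\Phi^*g$ is adapted, $\hat u$ has the form \eqref{eq:nondeg} along $\Phi(Z)$.

\begin{lemma}\label{lem:derivative}
At $(g_0,0,\rho_0)$, the derivative of $\hat u|_{M\setminus T}$ in the direction $\dot\rho$ is $G_M(\kappa\dot\rho)$.
\end{lemma}

\begin{proof}
Differentiate $\cF=0$ and use \eqref{eq:natural}. We get $L(\dot u-X_vu_0)=\kappa\dot\rho$, with $L=-\Delta_{g_0}$ and $\dot u-X_vu_0\in D\subset\cW$. Outside $T$ we have $X_v=0$.
\end{proof}

\section{Constructing global solutions}\label{sec:constructing}

From now on $Z\subset\R^n$ is real analytic, and $u_0$ is a local solution from Lemma~\ref{lem:local} with $\beta$ nowhere zero. Write $g_0$ for the Euclidean metric. Let $T_j=\{r\le j\delta\}$, where $\delta$ is so small that $u_0$ is defined on $T_6$. We will use the two shells
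\[
W'=\{\delta\le r\le2\delta\},\qquad W=\{3\delta\le r\le4\delta\}.
\]

\subsection{Uniform stability}
Lemma~\ref{lem:derivative} says that, to first order, the motion of the branch set is invisible from outside the tube. This allows us to transplant Theorem~\ref{thm:deform} to any ambient manifold, with constants that do not depend on it.

\begin{prop}\label{prop:stable}
There are $k$, $C$ and $\epsilon_0>0$, depending only on $u_0$ and $\delta$, with the following property. Let $(M,g)$ be Euclidean $\R^n$, or a closed connected Riemannian manifold containing a copy of $T_5$, with $\cI$ extended over $M\setminus Z$. Let $U$ be a $g$-harmonic section of finite energy on $T_5\setminus Z$, and suppose that
\[
\epsilon:=\|g-g_0\|_{C^k(T_5)}+\|U-u_0\|_{C^k(W)}\le\epsilon_0 .
\]
Then there are $\nu\in L^2(W')$ with $\|\nu\|\le C\epsilon$, a diffeomorphism $\Phi$ supported in $T_1$, and a nondegenerate $\Z/2$-harmonic function $u$ on $T_5$ with branch set $\Phi(Z)$, such that
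\[
u=U+G_M\nu\quad\text{on }T_5\setminus T_2 .
\]
As $(g|_{T_5},U|_W)\to(g_0,u_0)$ in $C^\infty$, we have $\Phi\to\id$ in $C^\infty$, and $\Phi^*u\to u_0$ over $T_3$ in the topology of $E$.
\end{prop}

\begin{proof}
As a model take $M_0=S^n$, with a metric $g_0$ that is Euclidean on a ball containing $T_6$. Using a fixed cutoff, extend $g|_{T_4}$ to a metric on $M_0$ close to $g_0$, and let $G_0$ be its Green operator. Choose a cutoff $\psi$ supported in $T_4$ and equal to $1$ on $T_3$. Choose another, $\psi'$, supported in $T_2$ and equal to $1$ near $T_1$.

Apply Theorem~\ref{thm:deform} to $\psi u_0\in E$, with $T=T_1$, $\eta=0$, and $\kappa=1$ on $W$. The source $\rho_0=-\Delta(\psi u_0)$ is supported in $W$. For $(g,\rho)$ near $(g_0,\rho_0)$, with $\rho$ supported in $W$, we get a solution $\hat u(g,\rho)$. The section $e=\hat u-G_0\rho$ is defined and harmonic on $M_0\setminus T_1$. Thus
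\[
\mu(g,\rho)=-\Delta_g\big((1-\psi')e\big)
\]
is a smooth map to $L^2(W')$. At $(g_0,\rho_0)$ it vanishes, and so does $D_\rho\mu$, by Lemma~\ref{lem:derivative}. The first two derivatives of $\mu$ are continuous, so for some $l$ we have
\begin{equation}\label{eq:mu}
\|\mu(g,\rho)\|\le C\varrho,\qquad \|D_\rho\mu(g,\rho)\dot\rho\|\le C\varrho\,\|\dot\rho\|_{C^l},
\end{equation}
whenever the $C^l$-distance $\varrho$ from $(g,\rho)$ to $(g_0,\rho_0)$ is small.

For $\nu\in L^2(W')$, put $U_\nu=U+G_M\nu$ and
\[
\rho(\nu)=-2\langle\nabla\psi,\nabla U_\nu\rangle-U_\nu\Delta_g\psi .
\]
This source is smooth and supported in $W$. Take $k$ sufficiently larger than $l$. By \eqref{eq:green} and interior elliptic estimates,
\[
\|\rho(0)-\rho_0\|_{C^l}\le C\epsilon,\qquad\|\rho(\nu_1)-\rho(\nu_2)\|_{C^l}\le C\|\nu_1-\nu_2\|,
\]
with $C$ independent of $M$. In view of \eqref{eq:mu}, for small $\epsilon$ the map $\nu\mapsto\mu(g,\rho(\nu))$ is a contraction of a ball of radius $O(\epsilon)$ in $L^2(W')$. Let $\nu$ be its fixed point, and let $\rho=\rho(\nu)$.

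On $M_0$, uniqueness of solutions in $\cW$ gives
\[
\psi U_\nu=G_0(\rho+\nu),\qquad(1-\psi')e=G_0\nu .
\]
Hence $\hat u=G_0\rho+e=U_\nu$ on $T_3\setminus T_2$. Define $u$ to be $\hat u$ on $T_3$ and $U_\nu$ outside $T_2$. Both pieces are harmonic. The last assertion holds because $\rho\to\rho_0$ in $C^\infty$.
\end{proof}

\subsection{Approximation}
In this subsection $G=G_{\R^n}$. Trivialize $\cI$ outside a ball containing $Z$, and let $\zeta$ be a compactly supported cutoff equal to $1$ near that ball. For a harmonic polynomial $p$, put
\[
U_p=(1-\zeta)p+G\Delta\big((1-\zeta)p\big).
\]
This is the unique harmonic section that has finite energy near $Z$ and equals $p+O(|x|^{2-n})$ at infinity. Let $\flux(U_p)$ be the integral of its radial derivative over a large sphere. Green's formula gives
\begin{equation}\label{eq:capacity}
\flux(U_1)=\int|\nabla U_1|^2>0 .
\end{equation}
The following lemma is proved by the duality argument of Lax \cite{Lax} and Malgrange \cite{Malgrange}.

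\begin{lemma}\label{lem:runge}
Let $K\supset Z$ be a compact set with connected complement, and let $K'\subset K\setminus Z$ be compact. Let $u$ be a harmonic section of finite energy on $O\setminus Z$, where $O$ is a neighborhood of $K$. Then, for every $k$, the section $u$ can be approximated on $K'$, together with its derivatives of order at most $k$, by sections $U_p$. If $\cI$ is nontrivial on $\R^n\setminus K$, we can also require that $\flux(U_p)=0$.
\end{lemma}

\begin{proof}
Let $\mu$ be a distribution supported in $K'$ that annihilates the allowed $U_p$. By the Hahn--Banach theorem, it suffices to show that $\mu(u)=0$. Using a local parametrix, we define $w=G\mu$. This section is harmonic away from $K'\cup Z$, has finite energy near $Z$, and decays at infinity. By Green's formula,
\[
\mu(U_p)=[w,p]:=\int_{|x|=R}(w\,\partial_Rp-p\,\partial_Rw)
\]
for large $R$. The numbers $[w,p]$ determine the expansion of $w$ in spherical harmonics. If they all vanish, then $w=0$ near infinity, and so $w=0$ on $\R^n\setminus K$ by analyticity.

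In the second case, Green's formula for $U_1$ and $U_p$ gives $\flux(U_p)=-[U_1-1,p]$. Hence $[w,p]=\lambda[U_1-1,p]$ for some constant $\lambda$ and all $p$. It follows that $w-\lambda U_1=-\lambda$ near infinity, so $w-\lambda U_1$ is parallel on $\R^n\setminus K$. Since $\cI$ is nontrivial there, $\lambda=0$, and again $w=0$ on $\R^n\setminus K$.

Let $\phi$ be a cutoff supported in $O$ and equal to $1$ near $K$. Then $\mu(u)=-\int w\,\Delta(\phi u)=0$, because $\Delta(\phi u)$ is supported away from $K$.
\end{proof}

\section{Branch sets in Euclidean space}\label{sec:euclid}

\subsection{Harmonic functions}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Admissibility is invariant under isotopy, and it is necessary by \eqref{eq:nondeg}. Conversely, let $Z$ be admissible. After a small isotopy we are in the setting of Section~\ref{sec:constructing}. The complement of $T_4$ is connected, so Lemma~\ref{lem:runge} gives sections $U_p$ that converge to $u_0$ in $C^\infty(W)$. Apply Proposition~\ref{prop:stable} with $M=\R^n$ and $U=U_p$. Extend the resulting $u$ by $U_p+G\nu$ outside $T_2$. This is a nondegenerate $\Z/2$-harmonic function with the stated asymptotics, and its branch set $\Phi(Z)$ is as close to $Z$ as we wish.
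\end{proof}

\subsection{Spanning hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{thm:nodal}]
After an isotopy, $Z$ is analytic and Lemma~\ref{lem:spanning} applies. Approximate the section $\beta$ from that lemma by an analytic one, and construct $u_0$. Since $r^{-3/2}u_0$ is smooth in $(r,\theta,t)$, one sheet of the zero set of $u_0$ makes a small angle with $F$ near $Z$. Shrinking $\delta$ and rotating $F$ in the normal disks, we arrange that $F$ agrees with this sheet in $T_6$.

Along $F$, the differentials of $u_0$ and of the section $f$ from Lemma~\ref{lem:spanning} are positively proportional. Patching the two, we extend $u_0|_{T_5}$ to a section $u_0$ of bounded support that vanishes transversely along $F\setminus Z$. Next, subtract $\frac12(\Delta u_0)u_0^2/|\nabla u_0|^2$, cut off to a neighborhood of $F$. This changes nothing in $T_5$, and afterwards $\rho=-\Delta u_0$ vanishes on $T_5\cup F$.

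Let $F_\ep$ be the closed $\ep$-neighborhood of $F$, and let $K_\ep=T_4\cup F_\ep$. For small $\ep$, the set $K_\ep$ deformation retracts onto $F$. Since $F$ has no closed components, Alexander duality shows that $\R^n\setminus K_\ep$ is connected. Choose a cutoff $\kappa_\ep$ that is $0$ on $F_{2\ep}$ and $1$ outside $F_{3\ep}$, and put $u_\ep=G(\kappa_\ep\rho)$. This section is harmonic near $K_\ep$. For $q>n$ we have
\[
u_0-u_\ep=G\big((1-\kappa_\ep)\rho\big),\qquad\|(1-\kappa_\ep)\rho\|_{L^q}=O(\ep^{1+1/q}).
\]
By elliptic estimates, $u_0-u_\ep$ is $o(\ep)$ in $C^1$ on compact subsets of $\R^n\setminus Z$, and in every $C^k(W)$.

By Lemma~\ref{lem:runge} we can choose $p=p_\ep$ so that $U_p-u_0$ is $o(\ep)$ in $C^1(K_\ep\setminus T_2)$ and in every $C^k(W)$. Define $u$ as in the proof of Theorem~\ref{thm:euclid}. We have $\|\nu\|=o(\ep)$, and so:
\begin{enumerate}
\item $u-u_0=o(\ep)$ in $C^1$ on $K_\ep\setminus T_3$;
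\item $r^{-3/2}(\Phi^*u-u_0)\to0$ uniformly on $T_4$, with all tangential derivatives.
\end{enumerate}

Fix a line field transverse to $F$ that is spanned by $\partial_\theta$ in $T_4$. Through each point of $F\setminus Z$, take a segment of its integral curve. Over $T_4$ we use segments of a fixed small angle. Outside $T_3$ we use segments whose length is a fixed small multiple of $\ep$. For small $\ep$, statements (1) and (2) show that $\Phi^*u$ has exactly one zero on each segment, and that this zero is transverse. The two descriptions agree on the overlap, so these zeros form a graph over $F\setminus Z$.

Near $Z$ we have $r^{-3/2}\Phi^*u\in\cS$. The graph is therefore given by $\theta=\theta_0(t)+O(r^{1/2})$, with the same bound on the tangential derivatives of the error. Thus its closure is a $C^1$ hypersurface with boundary $Z$, isotopic to $F$. Let $F'$ be its image under $\Phi$.
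\end{proof}

\subsection{Minimal hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Let $u$ and $\Phi$ be as in the proof of Theorem~\ref{thm:euclid}, with $T_6\subset\Omega$. Give $S^n$ a metric $g$ that is Euclidean on a ball containing $\overline\Omega$. Let $\phi$ be a cutoff supported in that ball and equal to $1$ near $\overline\Omega$. The metric $\Phi^*g$ is adapted. The section $\Phi^*(\phi u)$ lies in $E$, and its Laplacian is supported outside $\overline\Omega$.

Apply Theorem~\ref{thm:deform} to these data, keeping the metric and the source fixed and taking $\eta=\ep^2$. Push the solution forward by $\Phi$ to get a section $u_\ep$, branched along a submanifold $Z'$ close to $Z$. On $\Omega\setminus Z'$, the section $\ep u_\ep$ solves the minimal surface equation.

Along $Z'$ it has the form \eqref{eq:nondeg}, with $|\nabla u_\ep|=O(r^{1/2})$ and $|\nabla^2u_\ep|=O(r^{-1/2})$. Hence $\pm\ep u_\ep$ is a two-valued function of class $C^{1,1/2}$, and its graph is branched exactly along $Z'\times\{0\}$. Elsewhere the graph is a minimal immersion. On it, the vertical component of the upward unit normal is a positive Jacobi field, which implies stability. The branch set has codimension two, so a logarithmic cutoff extends both stationarity and the stability inequality across it.
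\end{proof}

\section{Branch sets in closed manifolds}\label{sec:closed}

\begin{definition}
A point $x$ of a closed connected Riemannian manifold is \emph{$d$-ample} if the following holds. For every homogeneous harmonic polynomial $p_j$ on $T_xM$ of degree $1\le j\le d$, there is an ordinary harmonic one-form on $M$ that equals $dh_j$ near $x$, where $h_j=p_j+O(|y|^{j+1})$ in normal coordinates $y$.
\end{definition}

\begin{prop}\label{prop:ample}
For every admissible $Z\subset\R^n$ there is a $d$ such that every closed connected Riemannian $n$-manifold with a $d$-ample point carries $Z$.
\end{prop}

\begin{proof}
The bundle $\cI$ is nontrivial outside $T_4$. By Lemma~\ref{lem:runge}, we can choose $p=\sum_{j=0}^dp_j$ with $\flux(U_p)=0$ and $\|U_p-u_0\|_{C^k(W)}<\epsilon_0/2$. Here $k$ and $\epsilon_0$ are as in Proposition~\ref{prop:stable}.

Let $x\in M$ be $d$-ample. We use the metric $\ep^{-2}g$ and the coordinates $y\mapsto\exp_x(\ep y)$, in which this metric converges to $g_0$ on compact sets. Place $Z$ in these coordinates, and extend $\cI$ trivially over the rest of $M$. The functions
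\[
h^\ep(y)=p_0+\sum_{j=1}^d\ep^{-j}h_j(\ep y)
\]
converge to $p$ on compact sets, and $dh^\ep$ extends to a harmonic one-form $\omega^\ep$ on $M$. Put $w^\ep=G_M\Delta((1-\zeta)h^\ep)$, noting that the source is supported where $d\zeta\ne0$. Then
\[
v^\ep=\omega^\ep-d(\zeta h^\ep)+dw^\ep
\]
is a closed and coclosed $\cI$-valued one-form on $M\setminus Z$. In the coordinate ball it equals $dU^\ep$, where $U^\ep=(1-\zeta)h^\ep+w^\ep$. Stokes's theorem on the exterior of a large coordinate sphere gives $\flux(U^\ep)=0$.

By \eqref{eq:hardy} and the Poincar\'e inequality on a fixed ball, the energy of $w^\ep$ is bounded. So any sequence $\ep\to0$ has a subsequence along which $w^\ep$ converges smoothly on compact subsets of $\R^n\setminus Z$. The limit has finite energy and is harmonic near infinity, so it equals $\lambda+O(|y|^{2-n})$ there for some constant $\lambda$. Consequently $U^\ep\to U_p+\lambda U_1$. This limit has zero flux, and \eqref{eq:capacity} forces $\lambda=0$.

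Thus Proposition~\ref{prop:stable} applies to $U^\ep$ for small $\ep$. The required form is $du$ on $T_5$ and $v^\ep+dG_M\nu$ outside $T_2$.
\end{proof}

\subsection{Generic metrics}
Let $m_d$ be the dimension of the space of polynomials of degree at most $d$ on $\R^n$. The harmonic ones without constant term form a space of dimension $b=m_d-m_{d-2}-1$. The next argument is in the spirit of Honda's transversality theorems \cite{Honda}.

\begin{lemma}\label{lem:generic}
If $b_1(M)\ge b$, then a given point $x\in M$ is $d$-ample for an open dense set of metrics.
\end{lemma}

\begin{proof}
Let $j_g$ send a class in $H^1(M;\R)$ to the $d$-jet at $x$ of the local primitive of its harmonic representative, normalized to vanish at $x$. The lowest order term of a harmonic function is a harmonic polynomial. Filtering by order of vanishing, we see that $j_g$ has rank at most $b$, with equality exactly when $x$ is $d$-ample. Since $j_g$ depends smoothly on $g$, this is an open condition.

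Suppose that on some open set of metrics the maximal rank is less than $b$, and is attained at $g$. The rank is then constant near $g$, so every derivative of $j_g$ maps $\ker j_g$ into $\operatorname{im}j_g$. Choose a nonzero harmonic form $\omega\in\ker j_g$.

Consider the distributions of order at most $d$ supported at $x$ that annihilate the constants and $\operatorname{im}j_g$. They form a space of dimension greater than $m_{d-2}$. So one of them, $\mu$, is not the Laplacian of a distribution supported at $x$. Solve $-\Delta w=\mu$ on $M$. Then $w$ is not constant on $M\setminus\{x\}$. By unique continuation $\omega$ is nonzero on a dense set, so there is a point $x'\ne x$ at which both $\omega$ and $dw$ are nonzero.

Since $n\ge3$, the tensor density $\sigma=g^{-1}d\mathrm{vol}_g$ can be varied arbitrarily by varying $g$. Under a variation $\dot\sigma$ supported near $x'$, the form $\omega$ changes by $d\dot h$, where $\dv(\sigma\,d\dot h)=-\dv(\dot\sigma\,\omega)$. Therefore
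\[
\mu(\dot h)=-\int\dot\sigma(\omega,dw).
\]
This is nonzero for a suitable symmetric $\dot\sigma$, which is a contradiction.
\end{proof}

\subsection{Hyperbolic metrics}
Here we use the familiar device of translating harmonic forms by the commensurator.

\begin{lemma}\label{lem:hyperbolic}
Let $M=\mathbb H^n/\Gamma$ be closed and arithmetic, with $b_1(M)>0$. For every $d$, some finite cover of $M$ has a $d$-ample point.
\end{lemma}

\begin{proof}
Let $\cV$ be the vector space of harmonic functions on $\mathbb H^n$ whose differential is invariant under a finite index subgroup of $\Gamma$. It contains a nonconstant function. It is preserved by the commensurator of $\Gamma$, which is dense in the group of orientation-preserving isometries by Borel's theorem \cite{Borel}. Hence its closure $\overline\cV$ in $C^\infty(\mathbb H^n)$ is preserved by that whole group.

Fix $o\in\mathbb H^n$, with stabilizer $\mathrm{SO}(n)$. The isotypic components of the space of harmonic functions are irreducible, and the $j$th consists of the harmonic extensions of the spherical harmonics $Y$ of degree $j$ on the sphere at infinity. The lowest order term of such an extension at $o$ is a nonzero multiple of the polynomial $Y$. Projecting onto these components, we see that $\overline\cV$ contains the $j$th one for some $j\ge1$.

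Harmonic extension commutes with isometries. Consider the Killing field whose boundary value is $e_1-x_1x$. It sends $Y$ to
\[
\partial_1Y-jx_1Y=\frac{j+n-2}{2j+n-2}\,\partial_1Y-jY',
\]
where $Y'$ is the component of $x_1Y$ of degree $j+1$. For suitable $Y$ both terms on the right are nonzero. So $\overline\cV$ contains the components of degrees $j\pm1$, and hence all components.

The $d$-jets at $o$ form a finite-dimensional space, so $\cV$ and $\overline\cV$ have the same image in it. Choose finitely many elements of $\cV$ that span this image. Their differentials descend to a common finite cover, in which the image of $o$ is $d$-ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Take $d$ from Proposition~\ref{prop:ample}. Part (1) follows from Lemma~\ref{lem:generic}, and part (2) from Lemma~\ref{lem:hyperbolic}.
\end{proof}

\end{document}
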